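\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\KK}{{\mathbb K}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\II}{{\mathrm{II}}}
\newcommand{\tr}{\operatorname{tr}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\numberwithin{equation}{section}

\title[Normal forms and generic analytic domains]{Quantum Birkhoff normal forms and the spectral determination of generic analytic domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}
\label{s1}

The aim of this note is to invert the quantum Birkhoff normal form of a closed billiard trajectory. By the work of Guillemin \cite{G}, Zelditch \cite{Z1} and Iantchenko--Sj\"ostrand--Zworski \cite{ISZ}, this normal form can be read off the spectrum of the Laplacian. We show that, for a generic trajectory which retraces itself, it determines in turn the Taylor series of the boundary at an end point. It follows that {\em generic real analytic domains, in any dimension, are distinguished by their spectra}. Neither symmetry nor convexity is assumed.

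Let $\Omega\subset\RR^n$, $n=d+1\geq2$, be a domain, that is, a connected open set with smooth boundary. Let $\Delta$ be its Dirichlet or Neumann Laplacian. The version of Kac's problem \cite{K} to which wave trace methods are best suited is the following:

\begin{quote}
Does the spectrum of a bounded real analytic domain determine it up to a Euclidean isometry?
\end{quote}

To say what generic means, fix a bounded real analytic domain $\Omega_0$. Let $\mathcal B$ be a separable Banach space of real analytic functions on $\partial\Omega_0$, continuously and densely embedded in $C^\infty(\partial\Omega_0)$. An example is the closure of the real polynomials in the supremum norm over a complex tube around $\partial\Omega_0$. For small $u\in\mathcal B$, the normal graph of $u$ bounds a domain $\Omega_u$. A class of domains is {\em residual} if, for all such $\Omega_0$ and $\mathcal B$, it contains $\Omega_u$ for a residual set of small $u$.

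\begin{thm}
\label{t:1}
For every $n\geq2$ there is a residual class $\cG$ of bounded real analytic domains in $\RR^n$ such that two domains in $\cG$ with the same Dirichlet spectrum, or with the same Neumann spectrum, are congruent.
\end{thm}

The class $\cG$ is defined by two explicit conditions, (G1) and (G2) in Sect.~\ref{s5}. The topology of the domains is arbitrary, and no orbit or length is marked.

Behind Theorem \ref{t:1} is a local result, valid for smooth boundaries. By a {\em reflecting orbit} we mean a primitive closed billiard trajectory $\gamma$ which meets the boundary only transversally. Near a reflection point $p_j$, with inward unit normal $\nu_j$, we parametrize the boundary by
\begin{equation}
\label{eq:F}
F_j(x)=p_j+x+f_j(x)\nu_j\,,\qquad x\in T_{p_j}\partial\Omega\simeq\RR^d\,,\qquad f_j(x)=O(|x|^2)\,,
\end{equation}
using an orthonormal frame at $p_j$. Let $\KK_0$ be the field generated by the Cartesian coordinates of the points $p_j$ and of the frames. We call $\gamma$ {\em generic} if, for some choice of coordinates and frames, the Taylor coefficients of order $\geq2$ of the $f_j$, taken at the distinct reflection points, are algebraically independent over $\KK_0$. This excludes countably many algebraic hypersurfaces in the spaces of finite jets.

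We state the local result here for bouncing ball orbits, that is, orbits with two reflections. The general version is Theorem \ref{t:4}.

\begin{thm}
\label{t:2}
Let $\gamma$ and $\tilde\gamma$ be bouncing ball orbits of the same length in $\Omega$ and $\widetilde\Omega$. Suppose that $\gamma$ is generic and that, for all $k\geq1$, the iterates $\gamma^k$ and $\tilde\gamma^k$ are non-degenerate and have the same wave invariants. Then, after a Euclidean isometry, $\gamma=\tilde\gamma$ and the two boundaries agree to infinite order at both end points.
\end{thm}

Here $\tilde\gamma$ need not be generic. Outside two convex bodies there is only one trapped orbit, and we obtain uniqueness among all competitors of that kind:

\begin{thm}
\label{t:3}
Let each of $K,\widetilde K\subset\RR^n$ be a union of two disjoint compact convex bodies with real analytic boundaries of positive curvature. Suppose that the trapped orbit of $K$ is generic. If the exteriors of $K$ and $\widetilde K$ have the same Dirichlet resonances, or the same Neumann resonances, then $K$ and $\widetilde K$ are congruent.
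\end{thm}

The earlier results of this type rely on symmetry. Using an observation of Colin de Verdi\`ere \cite{CdV} on the classical normal form, Zelditch \cite{Z1} treated analytic plane domains with two mirror symmetries, and a second proof was given in \cite{ISZ}. He then treated plane domains \cite{Z3}, and pairs of plane obstacles \cite{Z2}, with one mirror symmetry. Hezari and Zelditch treated centrally symmetric plane domains \cite{HZ2}, and domains in $\RR^n$ with all the symmetries of an ellipsoid \cite{HZ1}. In these theorems both domains have the symmetry. The question of how much of the boundary is determined by the normal form of the monodromy operator is asked in \cite{Z2}, and inversion without symmetry is posed as a problem in \cite{HZ1}. For potential wells the corresponding question has been studied in \cite{CdVG}, in one dimension, and recently by Wei \cite{W}, in two dimensions with one symmetry. By different methods, nearly circular ellipses are known to be determined among all smooth domains \cite{HZ3}. Polygons need not be determined \cite{GWW}.

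Symmetric domains are not generic in our sense, so the theorems above do not contain these results. We also stress that in Theorem \ref{t:1} both domains belong to $\cG$. We do not decide whether every analytic domain is determined by its spectrum.

Our approach does not compute the Taylor coefficients one after another. If a generic orbit has the same normal form as a second orbit, then derivations of the field $\CC$ show that the {\em linearized} normal form maps have essentially the same range. This range is a sum of pieces, one for each reflection point. A dimension count, which uses high powers of the semi-classical parameter, separates the pieces. It also shows that the piece of an end point determines the fibration of $T^*\partial\Omega$ in Birkhoff coordinates (Proposition \ref{p:3.3}). One more derivation then recovers the two fundamental forms of the boundary.

Several ideas come from elsewhere. That cubic terms and quantum corrections together reveal the odd Taylor coefficients goes back to \cite{Z3} and \cite{CdVG}, and higher corrections are used in \cite{W}. Recovering a generic point from the tangent space to the image of a map is the mechanism of Connelly's rigidity theorem \cite{C}, and the use of derivations is in the spirit of Ax \cite{A}. Condition (G1) is modelled on the transcendence condition of Le Gal \cite{LG}. The lemmas on closed orbits in Sect.~\ref{s5} are variants of results of Petkov and Stoyanov \cite{PS}. We prove them because we need them for analytic, non-convex domains in all dimensions.

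Identities between expansions in $h$ are understood modulo $O(h^\infty)$. All local objects are identified with their Taylor series, and complex coefficients are allowed. A tilde marks the objects attached to the second orbit or domain.

\section{Preliminaries}
\label{s2}

We recall the trace formula and the normal form, and then compute the first variation of the normal form.

Let $\gamma$ be a reflecting orbit of length $T$, with reflection points $p_j$, $j\in\ZZ/m\ZZ$. Its Poincar\'e map $\kappa$ acts on the oriented lines close to $p_0p_1$, and $P$ denotes the linear part of $\kappa$. Microlocally along $p_jp_{j+1}$, the solutions of $(h^2\Delta+1)u=0$ are
\[
u_j(z)=\int e^{i\omega_j(\zeta)\cdot(z-p_j)/h}\,v_j(\zeta)\,d\zeta\,,
\]
where $\omega_j(\zeta)$ is the unit vector, close to the direction of the segment, whose component orthogonal to the segment is $\zeta\in\RR^d$. For the Dirichlet problem put
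\[
E_j^+v_j=u_j\circ F_j\,,\qquad E_j^-v_{j-1}=u_{j-1}\circ F_j\,.
\]
For the Neumann problem insert the factor $\omega\cdot(\nu_j-\nabla f_j(x))$ in the integrals. By the law of reflection, the two phases have the same linear term in $x$, which we drop. By transversality, the $E_j^\pm$ are then elliptic $h$-Fourier integral operators near the origin. The boundary condition reads $v_j=S_jv_{j-1}$, and the {\em monodromy operator}, which quantizes $\kappa$, is
\begin{equation}
\label{eq:M}
M=S_m\cdots S_1\,,\qquad S_j=-(E_j^+)^{-1}E_j^-\,.
\end{equation}

By a {\em closed orbit} we mean any closed generalized geodesic of $\overline\Omega$ \cite[\S24.3]{H}. The Poisson relation \cite{PS} says that every singularity of $\tr\cos t\sqrt{-\Delta}$ in $t>0$ is the length of a closed orbit. Suppose that $\gamma^k$ is non-degenerate, that is, $\det(I-P^k)\neq0$, and that up to reversal it is the only closed orbit of length $kT$. Then $kT$ is an isolated singularity. If $\rho\in C_c^\infty(\RR)$ is supported close to $kT$ and equals $1$ near it, then
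\begin{equation}
\label{eq:trace}
\int e^{it/h}\rho(t)\,\tr\cos t\sqrt{-\Delta}\,dt=\frac{o_\gamma}{2ik}\,\frac{d}{d(1/h)}\tr M^k\,.
\end{equation}
Here $o_\gamma=1$ if $\gamma$ coincides with its reverse, and $o_\gamma=2$ otherwise. The trace on the right is the stationary phase expansion at the fixed point,
\[
\tr M^k=e^{ikT/h}(a_{0k}+a_{1k}h+\cdots)\,,\qquad |a_{0k}|=|\det(I-P^k)|^{-1/2}\,.
\]
This is the Guillemin--Melrose formula \cite{GM}, in the monodromy form of \cite{SZ}. For that form in the presence of transversal reflections see \cite[\S5]{ISZ}, and also \cite{HZ1}. The {\em wave invariants} of $\gamma^k$ are the coefficients on the right of \eqref{eq:trace}. Knowing them is equivalent to knowing $o_\gamma\tr M^k$.

We call $\gamma$ {\em non-resonant} if the eigenvalues of $P$ are $\lambda_a^{\pm1}$, $1\leq a\leq d$, with $\lambda^\alpha\neq1$ for all $\alpha\in\ZZ^d\setminus0$. We then choose complex linear symplectic coordinates $Z=(X,\Xi)$ such that
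\[
(X_a\pm i\Xi_a)\circ P=\lambda_a^{\pm1}(X_a\pm i\Xi_a)\,,
\]
and put $\iota_a=X_a^2+\Xi_a^2$. Pseudodifferential operators are identified with their Weyl symbols in $\mathcal W=\CC[[Z,h]]$, with the Moyal product $*$. We set $\deg Z=1$, $\deg h=2$, and write $\cO_l$ for terms of degree at least $l$. The quantum Birkhoff normal form of \cite{IS} is
\begin{equation}
\label{eq:qbnf}
M=Ce^{iT/h}\,U^{-1}M_0U\,,\qquad M_0=\widehat P\,e_*^{iG/h}\,,\qquad U=e_*^{iA/h}\,.
\end{equation}
Here $C$ is a constant, $\widehat P$ is a metaplectic quantization of $P$, $A,G\in\cO_3$, and $G$ is a series in $\iota$ and $h$.

The construction consists of composing formal Fourier integral operators and of solving, in each degree, a linear equation with divisors $\lambda^\alpha-1$. In the complex formal setting it therefore applies to eigenvalues of every type. It also shows that the coefficients of $A$ and $G$ are {\em polynomials} in the Taylor coefficients of order $\geq3$ of the $f_j$. These polynomials are defined over $\KK_1$, the algebraic closure of the field generated by $\KK_0$ and the $f_j''(0)$. The factors $C$ and $\widehat P$ do not depend on the coefficients of order $\geq3$.

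The canonical transformation of $U$ provides {\em Birkhoff coordinates} for $\kappa$, again denoted by $Z$. Once the eigenvalues are labelled, they are unique up to complex rotations of the planes $(X_a,\Xi_a)$ and Hamilton flows of series in $\iota$.

It is convenient to encode $G$ by a Gaussian average. For $b\in\mathcal W$ put
\[
\langle b\rangle=\exp\Big(\frac12\sum_aw_a(\partial_{X_a}^2+\partial_{\Xi_a}^2)\Big)b\,\Big|_{Z=0}\in\CC[[w,h]]\,,\qquad B_\gamma=\langle G\rangle\,.
\]
Since $\langle\iota^\alpha\rangle=\alpha!(2w)^\alpha$, the series $B_\gamma$ determines $G$. The average depends only on the rotation invariant part of $b$, and rotation invariant elements commute. Hence $\langle b\rangle$ is unchanged by rotations, and by conjugation with $M_0$ or with any $e_*^{iF(\iota)/h}$. Averages can therefore be computed in any system of Birkhoff coordinates.

The next statement is essentially \cite[Theorem 3]{ISZ} combined with Fried's theorem \cite{Fr}. We include a proof because $\tilde\gamma$ is not assumed non-resonant.

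\begin{prop}
\label{p:2.1}
Let $\gamma$, $\tilde\gamma$ be reflecting orbits of the same length, whose iterates are non-degenerate and have the same wave invariants. If $\gamma$ is non-resonant, then so is $\tilde\gamma$, and $o_\gamma=o_{\tilde\gamma}$. For a suitable labelling, $\tilde\lambda_a=\lambda_a$ and $B_{\tilde\gamma}=B_\gamma$.
\end{prop}

\begin{proof}
The leading terms give, for all $k\geq1$,
\[
o_{\tilde\gamma}^4\prod_a(2-\lambda_a^k-\lambda_a^{-k})^2=o_\gamma^4\prod_a(2-\tilde\lambda_a^k-\tilde\lambda_a^{-k})^2\,.
\]
Distinct geometric progressions are linearly independent. Those occurring on the left have the ratios $\lambda^\alpha$, $\alpha\in\{-2,\dots,2\}^d$. Thus the group generated by the $d$ numbers $\tilde\lambda_a$ contains a free abelian group of rank $d$, and so it is free with basis $\tilde\lambda_a$. The two sets of ratios coincide, so the two bases are related by a linear map preserving a cube, which is a signed permutation. After relabelling, $\tilde\lambda_a=\lambda_a$, and then $o_\gamma=o_{\tilde\gamma}$.

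By Mehler's formula the Weyl symbol of $\widehat P^k$ is a Gaussian, and \eqref{eq:qbnf} gives
\[
\tr M^k=a_{0k}e^{ikT/h}\langle e_*^{ikG/h}\rangle\big|_{w=hv(k)}\,,\qquad v_a(k)=\frac{1+\lambda_a^k}{2(1-\lambda_a^k)}\,.
\]
If $G\neq\widetilde G$, let $Q$ be the part of lowest degree of the difference. The non-zero polynomial $\langle Q\rangle|_{h=1}$ then vanishes at every $v(k)$. This contradicts the linear independence of the sequences $k\mapsto\lambda^{k\alpha}$.
\end{proof}

We call $\gamma$ {\em symmetric} if $m=2r$, $p_{-j}=p_j$, and $p_0,\dots,p_r$ are distinct. This is a property of the orbit and involves no symmetry of the domain. The reflections at the {\em end points} $p_0$ and $p_r$ are perpendicular, and $r=1$ is the case of a bouncing ball orbit.

For $j\in\ZZ$, let $x_j(Z)$ be the coordinate, as in \eqref{eq:F}, of the $j$-th reflection point of the trajectory with Birkhoff coordinates $Z$. The components of $x_j$ Poisson commute, and $x_{j+m}=x_j\circ\kappa$. We write $x_j=x_j^{(1)}+x_j^{(2)}+\cdots$ for the expansion into homogeneous terms.

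Identify the phase space with $T^*\partial\Omega$ near an end point. The involution $\sigma(x,\xi)=(x,-\xi)$ satisfies $\sigma\kappa\sigma=\kappa^{-1}$. We call Birkhoff coordinates {\em adapted} to this end point if $\sigma$ equals $\sigma_0:(X,\Xi)\mapsto(X,-\Xi)$. Such coordinates exist. Indeed, the linear part of $\sigma$ exchanges the eigenlines of $\lambda_a^{\pm1}$, so a rotation makes it equal to $\sigma_0$. Then $\sigma_0\sigma$ is symplectic, tangent to the identity, and commutes with $\kappa$. By non-resonance it equals $\exp H_{F(\iota)}$ for some $F$, and $\exp H_{F/2}$ conjugates $\sigma$ to $\sigma_0$.

In adapted coordinates the position $x(Z)$ at the end point is even in $\Xi$. After a formal change of the variable $x$ we have
\begin{equation}
\label{eq:norm}
x(X,-\Xi)=x(X,\Xi)\,,\qquad x(X,0)=X\,.
\end{equation}
We call this the {\em normalized position map} of the end point.

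The following is a version of Hadamard's variational formula.

\begin{prop}
\label{p:2.2}
Let $\gamma$ be symmetric and non-resonant. There are linear maps $R_j:\CC[[x]]\to\CC[[w,h]]$, $0\leq j\leq r$, such that the derivative of $B_\gamma$ in the direction $\dot f_j=\phi_j=O(|x|^3)$ is $\sum_jR_j\phi_j$. For an end point,
\begin{equation}
\label{eq:R}
R_j\phi=\Big\langle\phi(\hat x)*b_0+h\sum_{a=1}^d(\partial_a\phi)(\hat x)*b_a\Big\rangle\,.
\end{equation}
Here $b_0,\dots,b_d\in\mathcal W$ with $b_0(0)\neq0$, and $\hat x$ is a $d$-tuple of commuting elements of $\mathcal W$ with $\hat x|_{h=0}=x_j$. Functions of $\hat x$ are formed with the Moyal product. For $0<j<r$, $R_j$ is the sum of two such maps, associated with $x_j$ and $x_{2r-j}$, which have the same value of $b_0(0)$.
\end{prop}

\begin{proof}
Differentiating the kernel of $E_j^\pm$, we get the factor $\frac ih\phi_j(x)\,\omega\cdot\nu_j$ from the phase. In the Neumann case the amplitude also contributes $-\omega\cdot\nabla\phi_j(x)$. Conjugation by $E_j^\pm$ turns functions of $\zeta$ into pseudodifferential operators. Hence
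\begin{align*}
S_j^{-1}\dot S_j&=(E_j^-)^{-1}\big(\dot E_j^-(E_j^-)^{-1}-\dot E_j^+(E_j^+)^{-1}\big)E_j^-\\
&=\frac ih(E_j^-)^{-1}\Big(\phi_j*b_0+h\sum_a\partial_a\phi_j*b_a\Big)E_j^-\,,
\end{align*}
with $b_0(0)=(\omega_{j-1}(0)-\omega_j(0))\cdot\nu_j=-2\cos\theta_j$, where $\theta_j$ is the angle of incidence. By \eqref{eq:M}, $M^{-1}\dot M$ is the sum of these terms, conjugated by $S_{j-1}\cdots S_1$. On the other hand, \eqref{eq:qbnf} gives
\[
UM^{-1}\dot MU^{-1}=\frac ih\dot G+Y-M_0^{-1}YM_0\,,\qquad Y=\dot UU^{-1}\,.
\]
The terms containing $Y$ cancel on taking averages, and Egorov's theorem identifies $\hat x|_{h=0}$. For $p_0$ we conjugate once more by $M_0$, to replace $x_{2r}$ by $x_0$.
\end{proof}

A formal change of the variable $x$ preserves both the range of $R_j$ and the form \eqref{eq:R}.

\section{Recovering the position map from the linearized normal form}
\label{s3}

Let $\gamma$ be symmetric and non-resonant. The leading behaviour of $R_j$ will be governed by the quadratic and cubic forms
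\begin{equation}
\label{eq:qc}
\begin{gathered}
q_a^j(\xi)=\tfrac12\big(\partial_{X_a}\,\xi\cdot x_j^{(1)}\big)^2+\tfrac12\big(\partial_{\Xi_a}\,\xi\cdot x_j^{(1)}\big)^2\,,\qquad 1\leq a\leq d\,,\\
c_j(\xi)=-\tfrac1{12}\,\xi\cdot x_j^{(2)}\big(H_{\xi\cdot x_j^{(1)}}\big)\,,\qquad\xi\in\CC^d\,,
\end{gathered}
\end{equation}
where the Hamilton field of a linear function is regarded as a vector. They do not depend on the choice of Birkhoff coordinates. A change of the variable $x$ changes them only by a linear substitution in $\xi$, since $x_j^{(1)}$ vanishes on that vector. Using coordinates adapted to $p_r$, we see that $q^{2r-j}=q^j$ and $c_{2r-j}=c_j$. For a normalized position map, $q_a(\xi)=\xi_a^2/2$.

\begin{lem}
\label{l:3.1}
Let $\gamma$ be a generic symmetric orbit.
\begin{enumerate}
\item[(i)] The orbit is non-resonant, and the subspaces $\Lambda_j=\ker x_j^{(1)}$, $0\leq j\leq2r$, are pairwise transversal.
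\item[(ii)] Each map $q^j:\CC^d\to\CC^d$ vanishes only at $0$, and so is finite of degree $2^d$.
\item[(iii)] If $d\geq2$ and $0<j<r$, then some $q_a^j$ is not the square of a linear form.
\item[(iv)] For generic $y\in\CC^d$, the polynomial
\[
\Pi(y,s)=\prod_{j=0}^r\ \prod_{q^j(\xi)=y}\big(s-c_j(\xi)\big)\in\CC[y,s]
\]
has $(r+1)2^d$ distinct roots $s$.
\end{enumerate}
\end{lem}

\begin{proof}
Trajectories are the critical sequences of $\sum|F_j(x_j)-F_{j+1}(x_{j+1})|$. By transversality, the mixed Hessian of each term is invertible. Successive linear changes of $x_1,\dots,x_r$, algebraic over $\KK_0$, bring the sum to the form
\[
\text{const}+\sum_j\Big(\tfrac12A_jx_j\cdot x_j-x_j\cdot x_{j+1}+V_j(x_j)\Big)+\cdots\,.
\]
The symmetric matrix $A_j=A_{-j}$ is an invertible affine function of $f_j''(0)$, and $V_j$ is a non-zero multiple of the cubic part of $f_j$. The omitted cubic terms depend only on the $2$-jets. Jacobi fields satisfy $x_{j+1}+x_{j-1}=A_jx_j$. If $(u_j^a)$ is a Jacobi field with multiplier $\lambda_a$, then $(u_{-j}^a)$ has multiplier $\lambda_a^{-1}$. By \eqref{eq:qc}, $q_a^j$ is a non-zero multiple of $(\xi\cdot u_j^a)(\xi\cdot u_{-j}^a)$.

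The assertions (i)--(iii) do not depend on the labelling of the eigenvalues. They amount to countably many Zariski open conditions on $(A_0,\dots,A_r)$, defined over $\overline\QQ$. By genericity it is enough to satisfy each condition in one example. Take
\[
A_0=tS\,,\qquad A_r=tS'\,,\qquad A_j=tI\quad(0<j<r)\,,
\]
with $S,S'$ positive definite and $t\to\infty$. The Jacobi operator is then positive, which gives the transversality in (i). Every Jacobi field splits into an unstable and a stable part, $x_j=u_j+s_j$, with
\begin{equation}
\label{eq:us}
u_{j+1}=\big(A_j+O(t^{-1})\big)u_j\,,\qquad s_{j-1}=\big(A_j+O(t^{-1})\big)s_j\,.
\end{equation}
In particular $u_{2r}=t^{2r}(S'S+o(1))u_0$.

Let $S,S'$ be diagonal, and let the eigenvalues of $S'S$ be multiplicatively independent. Then any given resonance fails for large $t$, and $q_a^j$ is a non-zero multiple of $\xi_a^2$. This proves (i) and (ii). For (iii), take $S,S'$ which do not commute and such that $S'S$ has simple spectrum. The direction of $u_{-j}^a$ tends to that of an eigenvector $u^a$ of $S'S$, and the direction of $u_j^a$ tends to that of $Su^a$. For some $a$ these directions differ.

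For (iv) we first show that the affine map $(V_j)_{j=0}^r\mapsto(c_j)_{j=0}^r$ is invertible. Its determinant is a rational function of the $A_j$, so we may use the same example. In Birkhoff coordinates $\kappa$ has no quadratic terms. The part of $x_j^{(2)}$ which is linear in $V$ is therefore the unique solution of
\[
A_jx_j^{(2)}-x_{j+1}^{(2)}-x_{j-1}^{(2)}=-\nabla V_j(u_j+s_j)\,,\qquad x_{j+2r}^{(2)}=x_j^{(2)}\circ P\,.
\]
Write $x_j^{(2)}=Q_j^+(u_j,u_j)+Q_j^0(u_j,s_j)+Q_j^-(s_j,s_j)$, with bilinear maps which are periodic in $j$. The equation splits into three. By \eqref{eq:us}, the equation for $Q^+$ is dominated by the term of index $j+1$, and the equation for $Q^-$ by the term of index $j-1$, both of size $t^2$. The equation for $Q^0$ is dominated by the term containing $A_j$. Hence
\[
Q_j^\pm=O(t^{-2})\,,\qquad A_jQ_j^0(u,s)=-V_j''(u)s+O(t^{-1})\,.
\]
Up to sign, $H_{\xi\cdot x_j^{(1)}}$ is the Jacobi field with $x_j=0$ and $x_{j+1}=\xi$. It has $u_j=-s_j=u$, where $\xi=(A_j+O(t^{-1}))u$. The linear part of our map is thus
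\[
c_j(\xi)=-\tfrac1{12}\,u\cdot V_j''(u)u+O(t^{-1})=-\tfrac12V_j(u)+O(t^{-1})\,,
\]
uniformly for bounded $u$ and $V$. This is invertible for large $t$.

It follows that, for a generic orbit, the coefficients of $c_0,\dots,c_r$ are algebraically independent over $\KK_1$. Choose a common regular value $y\in\KK_1^d\setminus0$ of the $q^j$. The points of its fibres have coordinates in $\KK_1$. An equality $c_j(\xi)=c_l(\xi')$ between two of the roots then forces $j=l$ and $\xi'=z\xi$ with $z^3=1$. Since $q^j(\xi')=q^j(\xi)\neq0$, we also have $z^2=1$, and so $\xi'=\xi$.
\end{proof}

By (iv), the maps $(q^j,c_j):\CC^d\to\CC^{d+1}$, $0\leq j\leq r$, are birational onto distinct irreducible hypersurfaces $H_j$, whose union is $\{\Pi=0\}$.

We study $R_j$ through its generating function $\cR_j(\xi,w,h)=R_j(e^{\xi\cdot x})$, which we divide by its constant term. Define the weight and the order of a monomial by
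\[
\operatorname{wt}(w^\alpha\xi^\beta h^l)=2|\alpha|-|\beta|+\tfrac32l\,,\qquad
\operatorname{ord}(w^\alpha\xi^\beta h^l)=|\beta|-|\alpha|-l\,,
\]
where $|\beta|=\sum\beta_a$. Later we shall allow $\beta\in\ZZ^d$. A series has order at most $l$ if all its monomials do.

\begin{lem}
\label{l:3.2}
Let $\gamma$ be symmetric and non-resonant.
\begin{enumerate}
\item[(i)] There are polynomials $A_{j\mu}(\xi,w,h)$ of weight $\mu\in\frac12\ZZ$ such that
\[
\cR_j=e_j\Big(1+\sum_{\mu>0}A_{j\mu}\Big)\,,\qquad e_j=\exp\big(w\cdot q^j(\xi)+h^2c_j(\xi)\big)\,.
\]
\item[(ii)] For an end point with normalized position map $x$, the series $\log\cR_j$ has order at most $1$. Its part of order $1$ reduces to $\frac12\sum w_a\xi_a^2$ at $h=0$. This part depends only on $x$, and it determines $x$.
\end{enumerate}
\end{lem}

\begin{proof}
It suffices to consider a single map \eqref{eq:R} with $b_0(0)=1$, because the two passages through an interior point have the same $q$, $c$ and $b_0(0)$. Put $\eta=h\xi$ and $v=w/h$, with $\deg\eta=1$ and $\deg v=0$.

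Write $e_*^{\xi\cdot\hat x}$ as an ordinary exponential $e^{\Theta/h}$, with $\Theta|_{\eta=0}=0$. Since the $\hat x_a$ commute,
\[
\partial_{\eta_a}\Theta=e^{-\Theta/h}\big(\hat x_a*e^{\Theta/h}\big)\,.
\]
The right side is a power series in $Z$, $h$ and the $Z$-derivatives of $\Theta$. By induction on the degree in $\eta$, we get $\Theta\in\CC[[Z,\eta,h]]$ and $\Theta=\eta\cdot x^{(1)}+\cO_3$. Moreover, $\Theta_0=\Theta|_{h=0}$ solves
\begin{equation}
\label{eq:HJ}
\partial_\eta\Theta_0=x\big(X+\tfrac i2\partial_\Xi\Theta_0,\ \Xi-\tfrac i2\partial_X\Theta_0\big)\,.
\end{equation}

Let $x$ and $x'$ be two maps with Poisson commuting components and with linear part $X$. Suppose that $x'-x$ begins in degree $l-1$. The commutation relations show that its part of that degree is $\partial_\Xi W$, with $W$ homogeneous of degree $l$ and $W(X,0)=0$. By \eqref{eq:HJ}, $\Theta_0'-\Theta_0=\vartheta+\cO_{l+1}$, where
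\[
\partial_\eta\vartheta=\tfrac i2\partial_\Xi\vartheta+\partial_\Xi W(X,\Xi-\tfrac i2\eta)\,,\qquad\vartheta|_{\eta=0}=0\,.
\]
The solution is
\begin{equation}
\label{eq:theta}
\vartheta=-i\big(W(X,\Xi+\tfrac i2\eta)-W(X,\Xi-\tfrac i2\eta)\big)\,.
\end{equation}
We apply this first to compare $x$ with its linear part, in linear symplectic coordinates in which $x^{(1)}=X$. The cubic part of $\Theta_0(0,\eta)$ is then
\[
-\tfrac14W(0,\eta)=-\tfrac1{12}\,\eta\cdot x^{(2)}(0,\eta)=c(\eta)\,.
\]

Moyal multiplication on the right by $b_0+\sum\eta_ab_a$ multiplies $e^{\Theta/h}$ by a series in $(Z,\eta,h)$ with constant term $1$. We absorb it into $\Theta$, which changes by an element of $h\cO_1$. Next, write $Z_a=(X_a,\Xi_a)$ and
\[
\exp\Big(\frac h2\sum_av_a\Delta_{Z_a}\Big)e^{\Theta/h}=e^{\Psi/h}\,.
\]
Then
\[
2\partial_{v_a}\Psi=\partial_{Z_a}\Psi\cdot\partial_{Z_a}\Psi+h\Delta_{Z_a}\Psi\,,\qquad\Psi|_{v=0}=\Theta\,.
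\]
By induction on the degree in $v$, $\Psi$ is a power series in $(Z,\eta,v,h)$, equal to $\eta\cdot x^{(1)}+v\cdot q(\eta)+\cO_3$. Setting $Z=0$ we obtain
\begin{equation}
\label{eq:log}
\log\cR=\frac1h\Big(v\cdot q(\eta)+\sum_{|\beta|+2l\geq3}\Psi_{\alpha\beta l}\,v^\alpha\eta^\beta h^l\Big)\,.
\end{equation}
The weights of $v$, $\eta$, $h$ are $\frac12$, $\frac12$, $\frac32$. So the sum contains finitely many terms of each weight, and all have weight at least $\frac32$. Equality holds only for $\alpha=0$, $l=0$, $|\beta|=3$, and these terms add up to $c(\eta)$. This proves (i).

By \eqref{eq:log}, $\log\cR$ has order at most $1$. Its part of order $1$ is $\Phi(v,\eta)/h$, where $\Phi=\Psi|_{Z=0,\,h=0}$. By the Hamilton--Jacobi equation for $\Psi|_{h=0}$, the series $\Phi$ is the formal critical value of
\[
Z\longmapsto\Theta_0(Z,\eta)-\sum_a\iota_a/2v_a\,.
\]
Hence it depends only on $x$. At $h=0$, with $\xi$ and $w$ fixed, $\Phi/h$ becomes the critical value of $\xi\cdot x(Z)-\sum\iota_a/2w_a$. By \eqref{eq:norm}, the critical point is $X_a=w_a\xi_a$, $\Xi=0$, and the value is $\frac12\sum w_a\xi_a^2$.

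Finally, let $x\neq x'$ both satisfy \eqref{eq:norm}. Then $W$ is non-zero and odd in $\Xi$. The critical point defining $\Phi$ is $(v\eta,0)+O(\eta^2)$, where $v\eta=(v_a\eta_a)_a$. By \eqref{eq:theta},
\[
\Phi'-\Phi=-2iW(v\eta,\tfrac i2\eta)+O(\eta^{l+1})\neq0\,.\qedhere
\]
\end{proof}

For a finite family of maps such as the $R_j$, let $\rho_N$ be the dimension of the image of the sum of their ranges in
\[
\CC[[w,h]]\big/(\text{terms of weight}>N)\,.
\]
By Lemma \ref{l:3.2}(i), the image of $R_j\phi$ in this quotient depends only on the $N$-jet of $\phi$. Each map therefore contributes at most $\binom{N+d}d$ to $\rho_N$. The following proposition is the main step.

\begin{prop}
\label{p:3.3}
Let $\gamma$ be a generic symmetric orbit. Then
\begin{equation}
\label{eq:rank}
\rho_N(R_0,\dots,R_r)=(r+1)N^d/d!+O(N^{d-1})\,.
\end{equation}
Let $\widetilde R$ be the map associated with an end point of any non-resonant symmetric orbit, and suppose that
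\begin{equation}
\label{eq:hyp}
\rho_N(R_0,\dots,R_r,\widetilde R)\leq(r+1)N^d/d!+O(N^{d-1})\,.
\end{equation}
Then the image $\widetilde H$ of $(\tilde q,\tilde c)$ is one of the $H_j$. If the corresponding $p_j$ is an end point, then the two end points have the same normalized position map, in suitable adapted coordinates.
\end{prop}

\begin{proof}
Let $\mathcal L_N$ be the span of the functionals which extract the coefficient of a monomial $w^\alpha h^l$ of weight at most $N$. It is graded by that weight. The number $\rho_N$ is the rank of the map $L\mapsto(L\cR_j)_j$ on $\mathcal L_N$, whose values are tuples of polynomials in $\xi$.

We shall use the following principle: {\em replacing each series by its part of lowest weight cannot increase this rank.} Indeed, if $L$ annihilates the series, then the top homogeneous part of $L$ annihilates their parts of lowest weight. These top parts span a space of the same dimension as the kernel.

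Put $\tau=h^2$. For $p\in\CC[y,s]$ and $b\in\{0,1\}$ define
\[
L_p^b\big(F_0(w,\tau)+hF_1(w,\tau)\big)=p(\partial_w,\partial_\tau)F_b(0,0)\,.
\]
Thus $y_a$ carries weight $2$, $s$ carries weight $3$, and $L_p^0e_j=p(q^j,c_j)$. By Lemma \ref{l:3.1}(iv), the map $p\mapsto(L_p^0e_j)_j$ is injective on polynomials of degree less than $(r+1)2^d$ in $s$. Those of weight at most $N$ form a space of dimension
\[
(r+1)2^d(N/2)^d/d!+O(N^{d-1})\,.
\]
This proves \eqref{eq:rank}, and the same lower bound for the family $(e_j)$.

We now assume \eqref{eq:hyp}, and use the normalized position map for $\widetilde R$. If $p=\Pi\,p_0$ with $p_0\in\CC[y]$, then $L_p^0$ annihilates every $e_j$, while
\[
L_p^0\tilde e=\Pi(\tilde q,\tilde c)\,p_0(\tilde q)\,.
\]
Unless $\Pi(\tilde q,\tilde c)=0$, these functionals add $2^{-d}N^d/d!+O(N^{d-1})$ to the rank, contrary to \eqref{eq:hyp}. Hence the irreducible hypersurface $\widetilde H$ is one of the $H_j$.

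Suppose that $p_j$ is an end point, say $j=0$, and normalize its position map as well. Then $q^0=\tilde q=q$, where $q_a=\xi_a^2/2$, and
\[
\prod_{\epsilon\in\{\pm1\}^d}\big(\tilde c(\xi)-c_0(\epsilon\xi)\big)=0\,.
\]
The change $(X,\Xi)\mapsto(\epsilon X,\epsilon\Xi)$ preserves adapted coordinates, and replaces $\xi$ by $\epsilon\xi$ in the normalized generating function. We may therefore assume that $\tilde c=c_0$, that is, $\tilde e=e_0$.

\smallskip
{\em Matching the generating functions at $h=0$.}
Let $\mathcal S$ be the ring of formal sums $\sum_{\mu\geq0}A_\mu$, where $A_\mu\in\CC[w,h,\xi^{\pm1}]$ has weight $\mu$. Put $\delta_a=\xi_a^{-1}\partial_{\xi_a}$, so that $\delta_ae^{w\cdot q}=w_ae^{w\cdot q}$. To an $h$-independent element $t=\sum t_{\alpha\beta}\xi^\beta w^\alpha$ of $\mathcal S$ we associate the operator
\[
\cT=\sum t_{\alpha\beta}\,\xi^\beta\delta^\alpha\,.
\]
Then $\cR_0^{-1}\cT\cR_0\in\mathcal S$, and at $h=0$ this equals $t$ plus terms whose weight exceeds the lowest weight in $t$. If $t$ has order at most $0$, so does $\cR_0^{-1}\cT\cR_0$. The reason is that $w_a$ has order $-1$, while $\delta_a$ lowers the order by $2$ and $\delta_a\log\cR_0$ has order at most $-1$.

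By Lemma \ref{l:3.2}(ii), $(\widetilde\cR/\cR_0)|_{h=0}$ has order at most $0$. Solving one weight at a time, we find $t$ of order at most $0$ such that
\[
\big(\widetilde\cR-\cT\cR_0\big)\big|_{h=0}=0\,.
\]
We claim that $\widetilde\cR=\cT\cR_0$. Granting this, $\widetilde\cR/\cR_0$ has order at most $0$, so $\log\widetilde\cR$ and $\log\cR_0$ have the same part of order $1$. Lemma \ref{l:3.2}(ii) then completes the proof.

\smallskip
{\em Proof of the claim.}
If the claim is false, the part of lowest weight of $\widetilde\cR-\cT\cR_0$ is $Qe_0$, where $0\neq Q\in\CC[w,h,\xi^{\pm1}]$ and $Q|_{h=0}=0$. The operator $\cT$ acts only on $\xi$, so it commutes with the functionals $L$. Replacing $\widetilde\cR$ by $\widetilde\cR-\cT\cR_0$ therefore does not change the rank. By the principle above, the family $(e_0,\dots,e_r,Qe_0)$ satisfies the bound \eqref{eq:hyp}.

Being homogeneous, $Q$ is either even or odd in $h$. Since $w_ae_0=(\delta_a-\tau\,\delta_ac_0)e_0$, we can write
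\[
Qe_0=h^b\sum_{l=0}^{\ell}\cT_l(\tau^le_0)\,,\qquad b\in\{0,1\}\,,\quad\cT_\ell\neq0\,,
\]
where the $\cT_l$ are differential operators in $\xi$ with Laurent polynomial coefficients. We cannot have $b=\ell=0$, for then $\cT_0e^{w\cdot q}=0$, and so $\cT_0=0$.

Take $p=\Pi^\ell p_0$ with $p_0\in\CC[y]$. Since $b=1$ or $\ell\geq1$, the functional $L_p^b$ annihilates every $e_j$. Also $L_p^b(h^b\tau^le_0)=(\partial_s^lp)(q,c_0)$, which vanishes for $l<\ell$. Hence
\[
L_p^b(Qe_0)=\ell!\;\cT_\ell\Big((\partial_s\Pi)(q,c_0)^\ell\,p_0(q)\Big)\,.
\]
By Lemma \ref{l:3.1}(iv), $(\partial_s\Pi)(q,c_0)\neq0$. As $p_0$ varies, subject to $L_p^b\in\mathcal L_N$, the argument of $\cT_\ell$ fills a space of dimension $2^{-d}N^d/d!+O(N^{d-1})$, consisting of polynomials of degree at most $N$.

The kernel of $\cT_\ell$ on polynomials of degree at most $N$ has dimension $O(N^{d-1})$. To see this, note that $\cT_\ell\xi^\beta=g(\beta)\xi^{\beta+\beta_0}$ plus lexicographically lower terms, for a fixed $\beta_0$ and a fixed polynomial $g\neq0$. The leading exponent of any element of the kernel must be a zero of $g$.

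These functionals therefore add $2^{-d}N^d/d!+O(N^{d-1})$ to the rank of the family $(e_j)$. This contradicts \eqref{eq:hyp}.
\end{proof}

\section{The normal form determines the boundary near an end point}
\label{s4}

We now prove the local theorem. Case (a) is Theorem \ref{t:2}. Case (b) is needed because some domains have no bouncing ball orbit, see \cite[\S1.3]{I}.

\begin{thm}
\label{t:4}
Let $\gamma$, $\tilde\gamma$ be symmetric orbits of the same length, whose iterates are non-degenerate and have the same wave invariants. Suppose that $\gamma$ is generic, and that one of the following holds:
\begin{enumerate}
\item[(a)] both are bouncing ball orbits;
\item[(b)] $\tilde\gamma$ is generic too, and $r\leq2$ if $n=2$.
\end{enumerate}
Then a Euclidean isometry carries the infinite jet of $\partial\Omega$ at an end point of $\gamma$ to the infinite jet of $\partial\widetilde\Omega$ at an end point of $\tilde\gamma$. In case {\rm(a)} it does so at both end points.
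\end{thm}

We need an elementary fact.

\begin{lem}
\label{l:4.1}
Let $\Lambda_0,\dots,\Lambda_m\subset\CC^{2d}$ be pairwise transversal subspaces of dimension $d$. Let $Q_0,\dots,Q_m$ be homogeneous polynomials of the same degree, at least $3m+2$, such that $Q_j$ has degree at most $2$ on every translate of $\Lambda_j$. If $\sum Q_j=0$, then every $Q_j$ is zero.
\end{lem}

\begin{proof}
Fix $j$, and coordinates $(x,\xi)$ with $\Lambda_j=\{x=0\}$. For each $l\neq j$ choose three derivatives in directions belonging to $\Lambda_l$. The product of these $3m$ derivatives annihilates all $Q_l$ with $l\neq j$, and hence also $Q_j$. By transversality, the $x$-components of the directions are arbitrary. So the part of $Q_j$ of highest degree in $\xi$ is annihilated by all $x$-derivatives of order $3m$. It is homogeneous in $x$ of degree at least $3m$, and therefore vanishes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:4}]
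By Lemma \ref{l:3.1} and Proposition \ref{p:2.1}, both orbits are non-resonant, with the same eigenvalues, and $B_\gamma=B_{\tilde\gamma}$. We let derivations of the field $\CC$ act on power series coefficient by coefficient. Recall that there is a derivation which vanishes on a given subfield and takes prescribed values on a family algebraically independent over that subfield.

\smallskip
{\em Step 1: comparison of the ranges.}
Let $\KK$ be the field generated by $\KK_1$ and $\widetilde\KK_1$. It has finite transcendence degree. Let $\mathbb F_N$ be generated over $\KK_0$ by the Taylor coefficients of order at most $N$ of the $f_j$. The transcendence degree of $\KK\mathbb F_N$ over $\mathbb F_N$ is non-increasing in $N$, hence constant for $N\geq N_0\geq2$. Since $\gamma$ is generic, it follows that the coefficients of order $>N_0$ are algebraically independent over $\KK\mathbb F_{N_0}$.

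Given series $\phi_j$ with zero $N_0$-jet, there is thus a derivation $D$ which vanishes on $\KK$ and has $Df_j=\phi_j$. The coefficients of $B_\gamma$ and $B_{\tilde\gamma}$ are polynomials over $\KK$ in the respective Taylor coefficients. Applying $D$ to $B_\gamma=B_{\tilde\gamma}$, we get from Proposition \ref{p:2.2}
\[
\sum_{j=0}^rR_j\phi_j=\sum_{j=0}^{\tilde r}\widetilde R_j(D\tilde f_j)\,.
\]
Up to a finite-dimensional space, the ranges of the $R_j$ are therefore contained in the sum of the ranges of the $\widetilde R_j$. Hence
\[
\rho_N(R_0,\dots,R_r,\widetilde R_0,\dots,\widetilde R_{\tilde r})\leq(\tilde r+1)\binom{N+d}d+O(1)\,.
\]
By \eqref{eq:rank}, $r\leq\tilde r$. In case (b) the roles of the orbits can be exchanged, so $r=\tilde r$ in both cases. Thus \eqref{eq:hyp} holds for both end points of $\tilde\gamma$.

\smallskip
{\em Step 2: matching two end points.}
By Proposition \ref{p:3.3}, each of $\widetilde H_0$ and $\widetilde H_r$ is one of the $H_j$. We claim that at least one of them is $H_0$ or $H_r$. In case (a) there is no other choice. In case (b) with $n=2$, we have $\widetilde H_0\neq\widetilde H_r$, and there is at most one index with $0<j<r$. In case (b) with $n\geq3$, the maps $(\tilde q^0,\tilde c_0)$ and $(q^j,c_j)$ are birational onto $\widetilde H_0=H_j$. Every coordinate $y_a$ is a square in the function field of $\widetilde H_0$. So every $q_a^j$ is a square, and $j\in\{0,r\}$ by Lemma \ref{l:3.1}(iii).

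Number the points so that the matched end points are $p_0$ and $\tilde p_0$. Consider the formal symplectic map $T^*\partial\Omega\to T^*\partial\widetilde\Omega$ which is the identity in the adapted coordinates given by Proposition \ref{p:3.3}. It conjugates $\kappa$ to $\tilde\kappa$, because the normal forms agree. It maps fibres to fibres, because the normalized position maps agree. It also preserves the zero section $\{\Xi=0\}$. It is therefore the cotangent lift of a formal diffeomorphism $\chi$, possibly with complex coefficients. From now on we use the coordinates \eqref{eq:F} again.

Put $m=2r$. For both orbits the subspaces $\Lambda_0,\dots,\Lambda_m$ are pairwise transversal. For a generic orbit this is Lemma \ref{l:3.1}(i). For a non-resonant bouncing ball orbit, consecutive subspaces are always transversal, and $\Lambda_0=\{X=0\}$ is transversal to $\Lambda_2=P^{-1}\Lambda_0$ because $\lambda_a^2\neq1$. Consequently $\kappa$ has the generating function
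\[
\ell(x_0,x_m)=\operatorname*{crit}_{x_1,\dots,x_{m-1}}\ \sum_{j=0}^{m-1}|F_j(x_j)-F_{j+1}(x_{j+1})|\,,
\]
and likewise for $\tilde\kappa$. Since the orbits have the same length,
\begin{equation}
\label{eq:ell}
\tilde\ell\big(\chi(x_0),\chi(x_m)\big)=\ell(x_0,x_m)\,.
\end{equation}

\smallskip
{\em Step 3: the fundamental forms.}
Put $F=F_0$ and $\widetilde F=\widetilde F_0\circ\chi$. Let $\nu$, $g$, $\II$ be the inward unit normal and the two fundamental forms of $F$, and define $\tilde\nu$, $\tilde g$, $\widetilde\II$ in the same way from $\widetilde F$.

Choose a new derivation $D$, which vanishes on $\KK$, on the coefficients of order at most $3m+2$ of $\chi$ and of all the $f_j$ and $\tilde f_j$, and on all coefficients of $f_1,\dots,f_r$. By genericity we can also require that $Df_0\neq0$. Decompose
\[
DF=\phi\,\nu+dF(Y)\,,\qquad D\widetilde F=\tilde\phi\,\tilde\nu+d\widetilde F(\widetilde Y)\,,
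\]
where $Y$, $\widetilde Y$ are formal vector fields. Then $\phi\neq0$. For $0<j<m$, let $\tilde\phi_j$ be the normal component of $D\widetilde F_j$.

Apply $D$ to \eqref{eq:ell}. Derivations obey the chain rule, so the first variation formula for length applies. We obtain the following identity between functions on the common phase space:
\begin{equation}
\label{eq:abel}
\Gamma_+(x_0,\xi_0)+\Gamma_-(x_m,\xi_m)+2\sum_{j=1}^{m-1}\tilde\phi_j(\tilde x_j)\cos\tilde\theta_j=0\,.
\end{equation}
Here $(x_m,\xi_m)=\kappa(x_0,\xi_0)$, the $\tilde\theta_j$ are the angles of incidence along the trajectory in $\widetilde\Omega$, and
\[
\Gamma_\pm(x,\xi)=(\tilde\phi-\phi)\sqrt{1-|\xi|_{\tilde g}^2}\ \pm\ (\widetilde Y-Y)\cdot\xi\ +\ \phi\,\frac{|\xi|_g^2-|\xi|_{\tilde g}^2}{\sqrt{1-|\xi|_{\tilde g}^2}+\sqrt{1-|\xi|_g^2}}\,.
\]
The lowest homogeneous parts of these three terms have degrees $0$, $1$ and $2$ in $\xi$, so they cannot cancel. The lowest homogeneous part of $\Gamma_\pm$ therefore has degree at most $2$ in $\xi$. The lowest homogeneous part of the $j$-th term of the sum depends only on $\tilde x_j^{(1)}$.

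All terms in \eqref{eq:abel} begin in degree greater than $3m+2$. If some term were non-zero, the homogeneous parts of the lowest degree that occurs would contradict Lemma \ref{l:4.1}, applied to the subspaces $\widetilde\Lambda_j$. Hence $\Gamma_+=0$. Since $\phi\neq0$, this gives
\[
\tilde\phi=\phi\,,\qquad\widetilde Y=Y\,,\qquad\tilde g=g\,.
\]
Now apply $D$ to $\tilde g=g$. We have $Dg=\mathcal L_Yg-2\phi\,\II$, where $\mathcal L_Y$ is the Lie derivative, and similarly for $\tilde g$. So $\phi\,(\widetilde\II-\II)=0$, and therefore $\widetilde\II=\II$.

\smallskip
{\em Step 4: the isometry.}
The frames $(dF,\nu)$ and $(d\widetilde F,\tilde\nu)$ satisfy the same Gauss--Weingarten equations. Hence $\widetilde F-\tilde p_0=O(F-p_0)$, for a complex orthogonal matrix $O$ with $O\nu_0=\tilde\nu_0$. This matrix intertwines the real shape operators at $p_0$ and $\tilde p_0$, whose eigenvalues are simple by genericity. It therefore maps each real unit eigenvector to a real unit eigenvector, and so it is real. This proves the first assertion.

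In case (a), apply this isometry, so that $\widetilde F=F$. The critical path defining $\ell(x,x)$ runs from $F(x)$ to the second mirror along a normal to that mirror, and returns the same way. The length of this segment is $\ell(x,x)/2$. Its direction is determined by its tangential component, $-\frac12d(\ell(x,x))$. Thus $F$ and $\ell$ determine its other end, $F_1(x_1(x))$. The map $x\mapsto x_1(x)$ is a formal diffeomorphism, since its linear part solves $A_1x_1=2x$, in the notation of Lemma \ref{l:3.1}. By \eqref{eq:ell}, the second mirrors also agree to infinite order.
\end{proof}

\section{Applications to inverse problems}
\label{s5}

Two compact connected real analytic hypersurfaces with the same infinite jet at one point coincide. With \eqref{eq:trace}, Theorem \ref{t:2} thus gives a statement of the same type as those of \cite{Z3} and \cite{HZ1}, without symmetry:

\begin{coro}
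\label{c:5.1}
Let $\mathcal D_T$ be the class of bounded real analytic domains in $\RR^n$ with connected boundary, having a bouncing ball orbit of length $T$ whose iterates are non-degenerate and are the only closed orbits of their lengths. If this orbit is generic for $\Omega\in\mathcal D_T$, then the Dirichlet (or Neumann) spectrum determines $\Omega$ among all domains in $\mathcal D_T$.
\end{coro}

\begin{proof}[Proof of Theorem \ref{t:3}]
By the Poisson formula for resonances, the resonances with their multiplicities determine the regularized wave trace modulo $C^\infty((0,\infty))$. See \cite{BGR}, \cite{Me} for odd $n$, and \cite{Zw} for even $n$. The Poisson relation and the local formula \eqref{eq:trace} hold for this trace, see \cite{BGR}, \cite{Z2}. The only closed orbits are the iterates of the shortest segment between the two bodies, and they are hyperbolic. So the two trapped orbits have the same length and the same wave invariants. Theorem \ref{t:2} and analytic continuation on each of the two boundaries complete the proof.
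\end{proof}

We turn to Theorem \ref{t:1}. Let $\Omega$ be bounded and analytic, and put $\Sigma=\partial\Omega$. For $z=(x,v)$ in the unit tangent bundle $S\Sigma$, let $\varkappa(z)=\II_x(v,v)$ be the normal curvature. No line is tangent to $\Sigma$ to infinite order. By \cite[\S24.3]{H} and \cite{PS}, a generalized geodesic is then determined by any one of its tangent vectors, and a closed orbit consists of finitely many straight segments and gliding arcs. The gliding arcs are geodesics of $\Sigma$ along which $\varkappa\geq0$. They join segments tangentially, at points where $\varkappa=0$.

Let $J^N$ be the variety of $N$-jets of hypersurfaces in $\RR^n$, the base point included. We define $\cG$ by two conditions.

\begin{enumerate}
\item[(G1)] For all $N\geq1$ and all distinct $p_1,\dots,p_s\in\Sigma$, the $N$-jets of $\Sigma$ at these points lie in no subvariety of $(J^N)^s$ which is defined over $\QQ$ and has codimension greater than $sd$. Equivalently, they generate a field of transcendence degree at least $s(\dim J^N-d)$.
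\item[(G2)] Every primitive closed orbit containing a gliding arc is a non-degenerate closed geodesic of $\Sigma$, along which $\varkappa>0$. Its length is incommensurable with the length of every reflecting orbit.
\end{enumerate}

\begin{lem}
\label{l:5.2}
The class $\cG$ is residual.
\end{lem}

\begin{proof}
We use the Sard--Smale theorem \cite{Sm} in the following form. Consider a smooth system of finitely many equations in $u\in\mathcal B$ and in finitely many further unknowns, and consider those solutions at which its differential is onto. If there are more equations than further unknowns, these solutions project to a meagre set of $u$. If the numbers are equal, they are non-degenerate in the further unknowns for all $u$ outside a meagre set. Since $\mathcal B$ is dense in $C^\infty$, surjectivity can be tested with arbitrary smooth normal displacements $\phi$ of $\Sigma$. Only countably many systems will occur.

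For (G1) the unknowns are the $s$ points. The multijet map is a submersion, and each excluded subvariety is a finite union of manifolds of codimension greater than $sd$. So (G1) is residual.

For (G2), consider finitely many geodesic arcs of $\Sigma$ which, taken together, never have the same tangent line twice at the same point. They cross at finitely many points. By analyticity, $\varkappa$ has finitely many zeros on each. Each arc thus has a point, outside any given finite set, which is visited only once and at which $\varkappa\neq0$. Let $\phi$ be supported near this point and vanish on the arc. The metric changes by $-2\phi\,\II$, and the Jacobi equation acquires the forcing term $-\varkappa\nabla\phi$. This is an arbitrary field normal to the arc and supported in a short subarc. Hence:
\begin{quote}
$(*)$ Such displacements, together with a change of the length of the arc, move its final point in $S\Sigma$ in an arbitrary direction.
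\end{quote}

Suppose that a closed orbit contains both segments and gliding arcs. Let it have $a$ distinct maximal gliding arcs, counted up to reversal. By the uniqueness of generalized geodesics, $(*)$ applies to them. Let their ends form a set of $b\leq2a$ points, and let there be $c$ other distinct reflection points. We take as unknowns these points and the lengths of the arcs, $(b+c)d+a$ numbers in all. We retain the following equations:
\begin{itemize}
\item the law of reflection, for one passage through each of the $c$ points ($cd$ equations);
\item the tangency of one adjoining segment at each of the $b$ points, and $\varkappa=0$ in its direction at one of them ($b+1$ equations);
\item for each arc, the condition that the geodesic of the given length, starting along the tangential projection of the incoming segment, ends at the given point along the projection of the outgoing segment ($(2d-1)a$ equations).
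\end{itemize}
The number of equations exceeds the number of unknowns by $(d-1)(2a-b)+1>0$. The first two groups can be varied freely, using the $2$-jets at the $b+c$ points of displacements vanishing there. By $(*)$, the third group can be varied freely without affecting the first two. So such orbits occur only for a meagre set of $u$.

For a primitive closed geodesic, the unknowns are a point of a local section of the geodesic flow and the length. There are $2d-1$ unknowns and $2d-1$ closing equations. By $(*)$, such geodesics are generically non-degenerate.

If $\varkappa\geq0$ has a zero along the geodesic, then its derivative vanishes there as well. Marking this point adds one unknown and two equations, which are controlled by the $3$-jet of $\phi$ at the point. So this case is meagre.

Finally, a rational relation with the length of a reflecting orbit having $c$ distinct points adds $cd$ unknowns, $cd$ reflection equations and one further equation. To vary the last equation alone, take a displacement supported near the point used in $(*)$, with $\int\varkappa\phi\neq0$, and close up the geodesic by $(*)$. Its length changes by $-\int\varkappa\phi$. So this case is meagre too.
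\end{proof}

\begin{lem}
\label{l:5.3}
Assume {\rm(G1)}. Every primitive closed orbit without gliding arcs is a generic reflecting orbit, and its iterates are non-degenerate. If it coincides with its reverse, it is symmetric. Two such orbits have incommensurable lengths, unless they are equal up to reversal.
\end{lem}

\begin{proof}
Let $S$ be the set of transversal reflection points of one or two such orbits. By the law of reflection, the tangent planes at these points are algebraic over the coordinates of $S$, and we choose frames with the same property. The $N$-jets are then algebraic over the coordinates of $S$ and the Taylor coefficients of orders $2,\dots,N$. There are exactly $|S|(\dim J^N-d)$ of these numbers, so by (G1) they are algebraically independent. This gives genericity. It also shows that the configuration $S$ lies in no semialgebraic set which is defined over $\QQ$ and has empty interior.

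In particular, no three points of $S$ are collinear. A point of tangency inside a segment would therefore be a new point. Adding it to $S$ would impose $d+1$ further conditions: it lies on a given line, and its tangent plane contains that line. This contradicts (G1).

The determinant of the Hessian of the length at an iterate is a polynomial in the $f_j''(0)$, with coefficients algebraic over the coordinates of $S$. It is non-zero when all $f_j''(0)=tI$ and $t$ is large. By algebraic independence, the iterates are non-degenerate.

Suppose that two passages through $p\in S$ had different unordered pairs of neighbouring points. The two angles at $p$ would have the same bisector. Moving a point which belongs to only one of the pairs destroys this property, so it defines a set with empty interior, which is impossible. Each point of $S$ thus has a well defined pair of neighbours. Hence each orbit either runs once around a polygon with at least three vertices, all distinct, or is symmetric. Moreover, orbits which differ up to reversal have no common vertex. A rational relation between their lengths again defines a set with empty interior, and is excluded.
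\end{proof}

The next lemma allows us to recognize the lengths of gliding orbits. Its proof combines Lazutkin's coordinate \cite{L} with the Birkhoff--Lewis argument.

\begin{lem}
\label{l:5.4}
The length of a non-degenerate closed geodesic $\Gamma$ of $\Sigma$, along which $\varkappa>0$, is a limit of lengths of closed, transversally reflected trajectories.
\end{lem}

\begin{proof}
Let $z=(x,v)\in S\Sigma$ be close to $\Gamma$. Consider the ray leaving $x$ with tangential direction $v$, at a small angle $\theta$ to $\Sigma$. By the implicit function theorem, the length $l$ of the chord and the billiard map $(z,\theta)\mapsto(z',\theta')$ are smooth up to $\theta=0$. We have $z'=z+l\,\mathcal X(z)+O(\theta^2)$, where $\mathcal X$ is the geodesic vector field.

Put $\dot\varkappa=\mathcal X\varkappa$. At arc length $t$ along the chord, the second derivative of the distance to $\Sigma$ is $-\varkappa-t\dot\varkappa+O(\theta^2)$. Hence
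\[
\theta=\tfrac12\varkappa l+\tfrac16\dot\varkappa l^2+O(l^3)\,,\qquad\theta'=\tfrac12\varkappa l+\tfrac13\dot\varkappa l^2+O(l^3)\,.
\]
In terms of $y=\theta\varkappa^{-1/3}$ and $Y=2\varkappa^{-2/3}\mathcal X$, the billiard map is
\[
(z,y)\longmapsto\big(z+yY(z)+O(y^2),\ y+O(y^3)\big)\,.
\]
Put $y=s/m$. In the variables $(z,s)$ this is an Euler step of size $1/m$ for the field $(sY,0)$, with an error which is $O(m^{-2})$ together with its derivatives. So the $m$-th iterate converges in $C^1$ to $(z,s)\mapsto(\exp(sY)z,s)$.

Let $s_0$ be the period of $\Gamma$ for $Y$. By non-degeneracy, the equation $\exp(sY)z=z$ cuts out the circle $\Gamma\times\{s_0\}$ transversally. For large $m$, the points whose $m$-th iterate has the same $z$ therefore form a circle which is $C^1$-close to this one. Along it, the length of the path with $m$ chords has the differential $(\cos\theta_m-\cos\theta_0)\,v\cdot dx$, and $v\cdot dx\neq0$. At a maximum of the length we get $\theta_m=\theta_0$, so the path is a closed trajectory. Its length tends to that of $\Gamma$ as $m\to\infty$.
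\end{proof}

\begin{proof}[Proof of Theorem \ref{t:1}]
The class $\cG$ is residual by Lemma \ref{l:5.2}. For a domain in $\cG$, Lemma \ref{l:5.3} and (G2) show that \eqref{eq:trace} applies to every iterate of every reflecting orbit. Their lengths are therefore isolated singularities of the wave trace. By the Poisson relation, any other positive singularity is the length of an iterate of a gliding closed geodesic. By Lemma \ref{l:5.4} and (G2), such a length is not isolated in the singular support. So the isolated positive singularities are exactly the lengths of the iterates of reflecting orbits. By Lemma \ref{l:5.3}, the primitive lengths are the smallest elements of their commensurability classes.

Let $\Omega,\widetilde\Omega\in\cG$ be isospectral, and let $\gamma$ be a symmetric orbit in $\Omega$. Then $\widetilde\Omega$ has a reflecting orbit $\tilde\gamma$ of the same length, and all their iterates have the same wave invariants. Both orbits are generic. By Proposition \ref{p:2.1}, $o_{\tilde\gamma}=o_\gamma=1$, so $\tilde\gamma$ is symmetric. Thus Theorem \ref{t:4}(b) applies to $\gamma$, provided that $r\leq2$ when $n=2$. If $\gamma$ is a bouncing ball orbit, then so is $\tilde\gamma$, by Step 1 of that proof, and case (a) applies as well.

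Suppose first that $\partial\Omega$ is connected. A theorem of Irie \cite[\S1.3]{I} states that a compact connected Riemannian manifold $Q$ with non-empty boundary and $H_j(Q,\partial Q;\ZZ)\neq0$ carries a billiard trajectory which is perpendicular to the boundary at both ends and has at most $j-1$ reflections in between. Take $Q=\overline\Omega$ and $j=n$. With Lemma \ref{l:5.3}, this gives a symmetric orbit with $r\leq n$. By Theorem \ref{t:4} and analytic continuation, an isometry maps $\partial\Omega$ onto a component of $\partial\widetilde\Omega$.

Suppose now that $\partial\Omega$ is disconnected. Divide its components into two non-empty groups, and take a shortest segment between the groups. Its interior avoids $\partial\Omega$. It lies in $\Omega$, because each component of $\RR^n\setminus\overline\Omega$ has connected boundary. It is therefore a bouncing ball orbit. So the graph whose vertices are the components of $\partial\Omega$, and whose edges are the bouncing ball orbits joining two of them, is connected. For each edge $\gamma$, Theorem \ref{t:4} gives an isometry $\mathcal I_\gamma$ which maps both of its components onto components of $\partial\widetilde\Omega$.

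If two edges $\gamma$, $\gamma'$ share a vertex, then $\mathcal I_\gamma\mathcal I_{\gamma'}^{-1}$ maps a component of $\partial\widetilde\Omega$ onto a component of $\partial\widetilde\Omega$. It must be the identity. Otherwise it would move some point of that component, and the $N$-jets at two distinct points would generate a field of transcendence degree at most $\dim J^N+n(n+1)/2$. For large $N$ this contradicts (G1). Hence all the $\mathcal I_\gamma$ coincide.

In both cases an isometry maps $\partial\Omega$ onto a union of components of $\partial\widetilde\Omega$. Exchanging the two domains shows that their boundaries have the same number of components. The isometry therefore maps $\partial\Omega$ onto $\partial\widetilde\Omega$, and $\Omega$ onto $\widetilde\Omega$.
\end{proof}

\end{document}
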